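# Exact linear programming and infeasibility detection in polynomial time and linear memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** First-order methods for linear programming keep only a few vectors in memory. Their guarantees, including those for detecting infeasibility, depend on condition measures that can be exponential in the input length. The known polynomial-time methods store matrices or long numbers and use at least quadratically many bits. We show that this trade-off is not inherent. We give a deterministic algorithm that solves every linear program with $m$ equality constraints and encoding length $L$ in polynomial time, using $O(m\log L)$ bits of working memory. This is a constant number of vectors of $m$ machine words, whatever the number of columns or the conditioning. The algorithm prints exact optimal solutions or exact Farkas certificates, and it extends to convex quadratic programming. We also prove that the usual floating-point methods cannot achieve this. A method built from linear combinations, inner products and rounded matrix-vector products needs nearly quadratic memory to detect infeasibility in time polynomial in the dimension and the logarithm of the condition number.

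## 1 Introduction

Memory is a main reason to solve a linear program (LP) with a first-order method. The primal-dual hybrid gradient method (PDHG), for instance, reads the constraint matrix through matrix-vector products and stores a few vectors. It can therefore run on problems for which no factorization fits in memory.

A general-purpose solver must also recognize problems that have no solution. Applegate, Díaz, Lu and Lubin [1] showed that the iterates of PDHG diverge along a ray whose direction certifies infeasibility, and that the normalized iterates approach this direction at rate $O(1/k)$. The constant in this rate can be exponential in the input length, as can the condition measures in later linear rates. The ellipsoid and interior-point methods decide feasibility in polynomial time, but they give up the memory advantage. This leads to the question we study:

> *Can infeasibility be decided exactly, in polynomial time, with no more memory than a first-order method uses?*

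We show that it can. We consider the pair

$$\min\{c^\top x : Ax=b,\ x\ge0\},\tag{P}$$

$$\max\{b^\top y : A^\top y\le c\},\tag{D}$$

with $A\in\mathbf Z^{m\times n}$ and integer $b,c$. More generally, we consider

$$\min\{f(y):A^\top y\le c\},\qquad f(y)=\tfrac12y^\top Qy-b^\top y,\tag{Q}$$

where $Q$ is an integer symmetric positive semidefinite matrix. The next example shows that avoiding matrices is not enough, since a single vector may already be too large.

**Example 1.** Consider the constraints $x_1=1$ and $x_{k+1}-3x_k=0$ for $k<m$, with $x\ge0$. The only solution is $x_k=3^{k-1}$. It takes $\Theta(m^2)$ bits in binary fixed or floating point.

Low accuracy does not help. The vector $y_k=3^{1-k}$ satisfies $b^\top y=1$ and $A^\top y=3^{1-m}e_m$. For $m\ge18$ it passes as a certificate of infeasibility at tolerance $10^{-8}$, although the problem is feasible.

An algorithm with linear memory must therefore work with points that it never holds in full.

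### 1.1 Main contributions

The input is read-only, the output is write-only, and memory means the remaining work space. We write $L$ for the input length and call $O(\log L)$ bits a *word*.

**Polynomial time in linear memory** (Theorem 2). We solve (P), (D) and (Q) exactly, in deterministic polynomial time, with $O(m)$ words. When there is no solution, we print an exact certificate. To our knowledge, no polynomial-time algorithm for general LP using $m^{2-\varepsilon}$ bits was known, even with coefficients of constant size.

| Method | Worst-case time | Memory |
|---|---|---|
| PDHG and restarted variants | polynomial in condition measures | $O(m+n)$ numbers |
| Ellipsoid and interior-point methods | polynomial in $L$ | at least quadratic in $m$ |
| This paper | polynomial in $L$ | $O(m)$ words |

**A forward-backward method with a short state** (Theorem 1). We follow the central path by proximal gradient steps, in a metric defined by a basis of nearly maximal volume. Small relative changes in the slacks of such a basis cause only small relative changes in all other slacks. The point produced by the gradient step can then be stored as a basis and one short floating-point number per basis element. The iterate is the proximal image of that point, and its digits are recomputed on demand.

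**A lower bound for floating-point methods** (Theorem 3). Consider methods that keep $S$ vectors of length $n$, form linear combinations and inner products, and multiply by the matrix with $\beta$ correct bits. To detect infeasibility with polynomially many products, they need $S\beta=\Omega(n/\log n)$. This covers PDHG with any scalar step-size rule, restart scheme or limited-memory acceleration.

The algorithm is a complexity result. Its running time is a polynomial of high degree, and we make no claim of practical speed.

### 1.2 Related work

**First-order methods and infeasibility.** The analysis of [1] was extended to quadratic and some conic programs by Jiang, Moursi and Vavasis [2]. Park and Ryu [3] found the optimal black-box rate. Restarts give linear convergence on LP, in both the feasible and infeasible cases [4, 5]. Cole, Hertrich, Tao and Végh [6] obtain a bound polynomial in the circuit imbalance. None of these bounds is polynomial in $L$.

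**Polynomial-time algorithms.** LP and convex quadratic programming are solvable in polynomial time [7–9]. OpenAI recently gave a strongly polynomial algorithm for LP [10], whose exponent is studied in [11]. We know of no subquadratic memory bound for any of these algorithms.

**Small-space algorithms.** The closest work is by Liu, Nguyen and Yang [12]. They solve integer linear systems of arbitrary conditioning in near-linear space and derive an approximate LP solver. Its memory grows with the logarithms of the accuracy and conditioning, so it is quadratic at the accuracy needed for exact answers. Streaming interior-point methods use quadratic space [13]. Black-box convex problems have memory lower bounds [14, 15], which do not apply when constraints can be reread.

**Borrowed ideas.** Bases of nearly maximal volume go back to Knuth [16], and bases are used to precondition interior-point methods [17]. Keeping only a scaling vector between iterations appears in [18, 19]. A rounding step that controls the length of interior-point iterates appears in [20]. Linear algebra by repeated products modulo a prime is in the spirit of Wiedemann [21]. The new ingredient in the upper bound is an encoding of the iterate whose length depends only logarithmically on $n$, on the data and on the accuracy.

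**Finite precision.** Greenbaum [22] showed that rounded Lanczos behaves like exact Lanczos on a matrix with clustered eigenvalues. Musco, Musco and Sidford [23] proved degree lower bounds for polynomials on such clusters. We combine these ideas with moment matching, as in [24], to treat every method with a bounded number of vectors.

### 1.3 Outline

Section 2 collects background. Section 3 analyzes the forward-backward method, and Section 4 derives exact solutions and certificates. Section 5 proves the lower bound. Section 6 lists open questions.

### 1.4 Notation

We write $[n]=\{1,\dots,n\}$. The $j$th column of $A$ is $a_j$, and $A_E$ consists of the columns indexed by $E$. The norm $\|\cdot\|$ is Euclidean, and $\log$ is the natural logarithm. We assume $m,n\le L$. Rational numbers are pairs of integers and need not be reduced.

## 2 Preliminaries

**Certificates.** We use three systems:

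$$x\ge0,\quad Ax=0,\quad c^\top x<0;\tag{1}$$

$$A^\top y\le0,\quad Qy=0,\quad b^\top y>0;\tag{2}$$

$$x\ge0,\quad A^\top y\le c,\quad Ax+Qy=b,\quad x^\top(c-A^\top y)=0.\tag{3}$$

By Farkas' lemma, (1) has a solution exactly when (Q) is infeasible. For $Q=0$, (2) has a solution exactly when (P) is infeasible. A feasible instance of (Q) has an optimal solution exactly when (2) has no solution [25]. We then call the instance *solvable*. A point $y$ is optimal exactly when (3) holds for some $x$. For $Q=0$, such a pair solves (P) and (D).

**Fact 1.** There is a polynomial $K=K(L)$ such that the following hold for every instance of length at most $L$.

1. If it is infeasible, then (1) has an integer solution with $\|x\|_\infty\le2^K$.
2. If it is solvable, then (3) has a solution with $\|x\|_\infty,\|y\|_\infty\le2^K$. The optimal value is a ratio of integers of absolute value at most $2^K$.

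Indeed, a nonempty rational polyhedron contains a point of polynomial length [26, Chapter 10]. The solutions of (3) with a fixed complementarity pattern form such a polyhedron.

**Computing with little memory.** We call a map *$m$-lean*, or just *lean*, if a deterministic Turing machine computes it in time polynomial in $L$ with $O(m\log L)$ bits of work space. Its output may be longer than its work space.

**Lemma 1.** A composition of a fixed number of lean maps is lean. So is a loop with polynomially many rounds, if it carries $O(m\log L)$ bits between rounds and each round is a lean function of the input and these bits.

*Proof.* Whenever the outer map needs a symbol of the inner map's output, rerun the inner map and count up to that symbol. The running times multiply and the work spaces add. In a loop, store the carried bits and reuse the remaining space in each round. ∎

**Fact 2** ([27, 28]). The sum and the product of a list of integers, and the quotient and remainder of two integers, are computable in deterministic logarithmic space.

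Sums, products, comparisons and rounding of rational numbers are therefore lean. The next lemma combines standard tools.

**Lemma 2.** The following tasks are lean:

1. computing the determinant of a rational matrix of order $d=O(m)$;
2. selecting a maximal independent subset of a list of vectors in $\mathbf Q^d$;
3. finding a solution of a consistent linear system in $d$ unknowns.

*Proof.* After clearing denominators, let $M$ be an integer matrix of order $d$. Fix a prime $p>d$ of polynomial magnitude. For each $i$, start from $v=e_i$ and apply $v\leftarrow Mv\bmod p$ a total of $d$ times, adding $v_i$ to the $k$th of $d$ accumulators after the $k$th product. This gives $\operatorname{tr}(M^k)\bmod p$ for $k\in[d]$. Since $p>d$, Newton's identities then give $\det M\bmod p$. Only $O(d)$ residues are stored at any time.

The number $\det M$ has polynomial length. We may thus use polynomially many primes of polynomial magnitude whose product exceeds $2|\det M|$. The Chinese remainder formula recovers $\det M$, and it is lean by Fact 2.

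For item 2, scan the list and test independence with a Gram determinant. For item 3, select a maximal independent set $I$ of rows of the system $Mu=r$. Then compute $u=M_I^\top(M_IM_I^\top)^{-1}r_I$ by Cramer's rule. ∎

## 3 A forward-backward method with a short state

This section treats problems with a known center. Let $G$ be a convex quadratic function on $\mathbf R^d$. Let $s_1,\dots,s_N$ be affine functions whose gradients $p_1,\dots,p_N$ span $\mathbf R^d$. Suppose that a point $z^0$ and a number $H>0$ satisfy

$$s_j(z^0)=H\quad(j\in[N]),\qquad \sum_{j=1}^Ns_j(z)=NH\quad(z\in\mathbf R^d).\tag{4}$$

Then $Z=\{z:s_j(z)\ge0\text{ for all }j\}$ is compact. By the inequality of arithmetic and geometric means, $z^0$ minimizes the barrier $\phi=-\sum_j\log s_j$. We call a point *interior* if all its slacks $s_j$ are positive.

**Theorem 1.** Suppose the data above are rational. Let $\varepsilon\in(0,1)$ and $U\ge\max\{1,\,G(z^0)-\min_ZG\}$ be given rationals. Algorithm 1 returns $z\in Z$ with $G(z)\le\min_ZG+\varepsilon$ after $O(N^2d^2\log(NU/\varepsilon))$ steps. The map from the input to $z$ is $d$-lean.

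To describe the algorithm, set

$$\kappa=512Nd,\qquad\gamma=\frac1{800\kappa d},\qquad\alpha=\frac1{8N},\qquad t_k=\frac{(1+\alpha)^k}{U}.$$

A *basis* is a set $B\subseteq[N]$ of size $d$ such that the $p_i$, $i\in B$, are independent. At an interior point $z$, a basis defines coefficients $T_{ji}$ by

$$\frac{p_j}{s_j(z)}=\sum_{i\in B}T_{ji}\frac{p_i}{s_i(z)}.$$

We call $B$ *good at $z$* if $|T_{ji}|\le2$ for all $j\in[N]$ and $i\in B$. A basis that maximizes $|\det(p_i/s_i(z))_{i\in B}|$ is good, by Cramer's rule.

A *code* is a tuple $(k,B,e,\tau)$ with $k\in\mathbf N$, $B$ a basis, $e\in\mathbf Z^B$ and $\tau\in(\gamma\mathbf Z)^B$. It represents the point

$$\operatorname*{argmin}_u\ \ t_kG(u)+\frac\kappa2\sum_{i\in B}\big(2^{-e_i}s_i(u)-\tau_i\big)^2.\tag{5}$$

The minimizer is unique because $B$ is a basis. The empty code represents $z^0$.

> **Algorithm 1.** Start with the empty code. Let $\bar k$ be the first index with $t_{\bar k}\ge(2N+2)/\varepsilon$.
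>
> For $k=1,\dots,\bar k$, repeat the following step $2/\gamma$ times. Here $z$ is the point represented by the current code.
>
> 1. Find a basis $B$ that is good at $z$.
> 2. For $i\in B$, set $e_i=\lceil\log_2s_i(z)\rceil$, $\ \rho_i=2^{-e_i}s_i(z)$ and $h_i=\rho_i^{-1}\sum_jT_{ji}$.
> 3. Let $\tau_i$ be a multiple of $\gamma$ nearest to $\rho_i+h_i/\kappa$.
> 4. Replace the current code by $(k,B,e,\tau)$.
>
> Print the point represented by the final code.

**Remark 1.** In the coordinates $2^{-e_i}s_i$, the vector $\rho+h/\kappa$ is the result of a gradient step on $\phi$. Formula (5) is the proximal step on $t_kG$. We round before the proximal step, so the rounding error need not be small relative to the curvature of $t_kG$, which can be exponentially large.

For $t>0$, let $F_t=tG+\phi$, let $z_t$ be its minimizer, and write $\delta_t(z)=F_t(z)-F_t(z_t)$. The proof of Theorem 1 uses two lemmas.

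**Lemma 3.** Let $z$ be interior and put $\delta=\delta_t(z)$. Then

1. $s_j(z_t)\le\exp(1+\delta)\,s_j(z)$ for all $j$;
2. $\phi(z_t)-\phi(z)\le\delta+N$;
3. $G(z)-\min_ZG\le(2\delta+2N)/t$.

*Proof.* Since $G$ is convex and $t\nabla G(z_t)=-\nabla\phi(z_t)$, every $u\in Z$ satisfies

$$tG(u)-tG(z_t)\ge\sum_j\Big(\frac{s_j(u)}{s_j(z_t)}-1\Big)\ge-N.\tag{6}$$

Put $\zeta_j=s_j(z)/s_j(z_t)$. Taking $u=z$ gives

$$\delta\ge\sum_j(\zeta_j-1-\log\zeta_j).$$

Each term is nonnegative, so $-\log\zeta_j\le1+\delta$. This is item 1. Since $\log\zeta\le\zeta-\log\zeta$ for $\zeta>0$, we also get $\sum_j\log\zeta_j\le\delta+N$, which is item 2. Finally,

$$tG(z)-tG(z_t)=\delta+\phi(z_t)-\phi(z)\le2\delta+N.$$

Together with (6), this gives item 3. ∎

**Lemma 4.** Let $t=t_k$, and let $z$ be interior with $\delta_t(z)\le2$. Let $z^+$ be the point represented by the code that one step computes from $z$. Then

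$$\tfrac12\le\frac{s_j(z^+)}{s_j(z)}\le\tfrac32\quad(j\in[N]),\qquad\delta_t(z^+)\le(1-\gamma)\,\delta_t(z)+\frac\gamma2.$$

*Proof.* For a displacement $\Delta$, put $r_j=p_j^\top\Delta/s_j(z)$ for $j\in[N]$, and $w_i=\rho_ir_i$ for $i\in B$. Then $r_j=\sum_iT_{ji}w_i/\rho_i$. Since $\rho_i\in(\frac12,1]$ and $B$ is good,

$$\|r\|_\infty\le4\sqrt d\,\|w\|,\qquad\nabla\phi(z)^\top\Delta=-\sum_jr_j=-h^\top w.\tag{7}$$

Write $\tau=\rho+(h+\xi)/\kappa$. The rounding error satisfies $\|\xi\|\le\sqrt d\,\kappa\gamma=1/(800\sqrt d)$.

We have $2^{-e_i}s_i(z+\Delta)=\rho_i+w_i$. Hence $\Delta^+=z^+-z$ minimizes

$$M(\Delta)=tG(z+\Delta)-tG(z)-(h+\xi)^\top w+\frac\kappa2\|w\|^2.$$

Suppose $\|r\|_\infty\le\frac12$. Then $-\log(1+r_j)\le-r_j+r_j^2$, and (7) gives $\|r\|^2\le16Nd\|w\|^2\le\frac\kappa4\|w\|^2$. Therefore

$$F_t(z+\Delta)-F_t(z)\le M(\Delta)+\xi^\top w-\frac\kappa4\|w\|^2\le M(\Delta)+\frac{\|\xi\|^2}\kappa\le M(\Delta)+\frac\gamma{800}.\tag{8}$$

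*The step is short.* Suppose that $\|r(\Delta^+)\|_\infty>\frac12$. Choose $\lambda\in(0,1)$ so that $\Delta=\lambda\Delta^+$ has $\|r(\Delta)\|_\infty=\frac12$. By (7), $\|w(\Delta)\|^2\ge1/(64d)$.

The quadratic $\sigma\mapsto M(\sigma\Delta^+)$ vanishes at $0$ and is minimized at $1$. It therefore equals $a(\sigma^2-2\sigma)$, where $a\ge\frac\kappa2\|w(\Delta^+)\|^2$. Thus

$$M(\Delta)\le-a\lambda^2\le-\frac\kappa2\|w(\Delta)\|^2\le-4N.$$

By (8), $F_t(z+\Delta)<F_t(z)-2$, which contradicts $\delta_t(z)\le2$. This proves the bounds on the slacks, and shows that (8) applies to $\Delta^+$.

*The step makes progress.* Let $\Delta^*=z_t-z$. Lemma 3 gives $-1<r_j(\Delta^*)\le\exp(3)-1<20$, so $\|w(\Delta^*)\|\le20\sqrt d$. By (7) and the convexity of $\phi$ and $F_t$,

$$\begin{aligned}
M(\Delta^+)\le M(\gamma\Delta^*)&\le F_t(z+\gamma\Delta^*)-F_t(z)+20\sqrt d\,\gamma\|\xi\|+200\kappa d\gamma^2\\
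&\le-\gamma\,\delta_t(z)+\frac\gamma{40}+\frac\gamma4.
\end{aligned}$$

Substituting this in (8) completes the proof. ∎

*Proof of Theorem 1.* **Accuracy.** We show by induction that $\delta_{t_k}(z)\le1$ at the end of stage $k$. For $k=0$ this holds because $z^0$ minimizes $\phi$ and $t_0=1/U$.

Suppose $\delta_t(z)\le1$. Put $t'=(1+\alpha)t$ and $\delta'=\delta_{t'}(z)$. Since $F_{t'}=(1+\alpha)F_t-\alpha\phi$, Lemma 3 gives

$$\delta'=(1+\alpha)\big(F_t(z)-F_t(z_{t'})\big)+\alpha\big(\phi(z_{t'})-\phi(z)\big)\le1+\alpha+\alpha(\delta'+N).$$

Hence $\delta'\le10/7$. By Lemma 4, $\delta_{t'}$ stays at most $2$ throughout the next stage. After $2/\gamma$ steps it is at most $\frac12+\frac32\exp(-2)<1$, which completes the induction.

Item 3 of Lemma 3 now gives the accuracy. There are $O(N\log(NU/\varepsilon))$ stages, each with $O(Nd^2)$ steps.

**Length of a code.** Each step changes each slack by a factor of at most two. So $|e_i|$ is at most $|\log_2H|+1$ plus the number of steps, which is polynomial in $L$. Also $|h_i|\le4N$, so $\tau_i$ is a multiple of $\gamma$ with $|\tau_i|\le2$. Thus $k$, each index in $B$, each $e_i$ and each $\tau_i$ fit in one word. A code takes $O(d)$ words.

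**Cost of a step.** The point (5) solves a linear system of order $d$. Its coefficients have polynomial length and depend only on the input and the current code. By Lemma 2, this point is a lean function of the input and the code, and so are the numbers $T_{ji}$ for any given basis.

To find a good basis, start with any basis. While some $|T_{ji}|>2$, replace $i$ by $j$. Each exchange more than doubles $|\det(p_i/s_i(z))_{i\in B}|$. This determinant is always a nonzero rational of polynomial length, so there are polynomially many exchanges. Only $B$ is carried between them.

Lines 2 and 3 are lean by Fact 2. The main loop carries only a code and two counters, so Lemma 1 finishes the proof. ∎

## 4 Exact solutions and infeasibility certificates

We now state the main result. Its proof is in Section 4.3.

**Theorem 2.** There is a deterministic algorithm that, given an instance of (Q) of length $L$, runs in time polynomial in $L$, uses $O(m\log L)$ bits of work space, and does the following.

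1. It decides whether (1) has a solution, and prints one if so.
2. It decides whether (2) has a solution, and prints one if so.
3. If neither has a solution, it prints a solution $(x,y)$ of (3).

In particular, for $Q=0$ it determines which of (P) and (D) are feasible. It prints an exact certificate for each infeasible problem, and exact optimal solutions when both are feasible.

**Remark 2.** The algorithm never stores a matrix. It reads entries of $A$, each of which is available from one product with a coordinate vector. For a dense instance with $n\ge m$, the work space is $O(\sqrt L\log L)$ bits.

**Remark 3.** By the standard reductions, $O(m)$ words and polynomial time suffice to solve exactly a zero-sum game with $m$ rows, a discounted Markov decision process with $m$ states, or a monotone linear complementarity problem with $m$ variables.

**Remark 4.** Reachability in a directed graph with $m$ vertices is the feasibility of a flow problem with $m$ equations. A bound of $m^{1-\varepsilon}\operatorname{polylog}L$ bits in Theorem 2 would therefore carry over to reachability. The best polynomial-time space bound we know for that problem is $m/2^{\Theta(\sqrt{\log m})}$ [29].

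### 4.1 Feasibility and optimal values

**Proposition 1.** It is lean to decide whether $A^\top y\le c$ is feasible. It is also lean to decide whether two solvable instances with $O(m)$ variables have the same optimal value.

*Proof.* Take $K$ from Fact 1. Append the constraints $-y_k\le2^K$ for $k\in[m]$, and number all the constraints $1,\dots,n+m$. Set

$$N=n+m+2,\qquad H=\max_j\big(|c_j|+2^K\|a_j\|_1\big),\qquad\Gamma=2^{K+1}nH.$$

In the variables $z=(y,\theta)\in\mathbf R^{m+1}$, define

$$s_j=c_j-a_j^\top y+\theta(H-c_j)\quad(j\le n+m),\qquad s_{N-1}=H\theta,\qquad s_N=NH-\sum_{j<N}s_j.$$

The gradients span $\mathbf R^{m+1}$, and (4) holds with $z^0=(0,1)$. If $y$ is feasible and $\|y\|_\infty\le2^K$, then $(y,0)\in Z$.

Every $(y,\theta)\in Z$ has $\theta\ge0$ and $c_j-a_j^\top y\ge-2H\theta$. For the original $n$ constraints, this gives

$$x^\top(c-A^\top y)\ge-\Gamma\theta\qquad\text{whenever }0\le x_j\le2^K\text{ for all }j\in[n].\tag{9}$$

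To decide feasibility, take $G=\Gamma\theta$. If the system is feasible, Fact 1 with $f=0$ shows that $\min_ZG=0$. Otherwise, let $x$ be the integer certificate from Fact 1. The left side of (9) then equals $c^\top x\le-1$, so $\min_ZG\ge1$. Theorem 1 with $\varepsilon=\frac12$ and $U=\Gamma+2^K$ distinguishes the two cases.

Now suppose the instance is solvable. Take $G=f(y)+\Gamma\theta$, and let $(x^*,y^*)$ be the pair from Fact 1. Convexity, (3) and (9) show that on $Z$,

$$f(y)\ge f(y^*)+(x^*)^\top(c-A^\top y)\ge f(y^*)-\Gamma\theta.$$

Since $(y^*,0)\in Z$, we get $\min_ZG=f(y^*)$. Theorem 1, with the same $U$, approximates this value within $2^{-2K-2}$. Choose $K$ large enough for both instances. Distinct optimal values differ by at least $2^{-2K}$, so the two approximations decide equality. ∎

### 4.2 Recovering points and certificates

Both procedures below store only a set of at most $m+1$ indices.

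**Proposition 2.** It is lean to compute an optimal solution of a solvable instance. In particular, it is lean to find a point in a nonempty polyhedron in $O(m)$ variables.

*Proof.* Start with $E=\varnothing$ and scan $j=1,\dots,n$. Add $j$ to $E$ if both of the following hold:

- $a_j$ is not in the span of the columns of $A_E$;
- after the constraints in $E\cup\{j\}$ are made equalities, the problem is still feasible and has the same optimal value.

A feasible restriction of a solvable instance is solvable, so Proposition 1 applies. Since $|E|\le m$, the scan is lean.

For the final $E$, let $V=\{y:A_E^\top y=c_E\}$, and let $Y$ be the nonempty set of optimal solutions in $V$. A constraint whose column lies in the span of $A_E$ is constant on $V$, so it holds throughout $V$. Every other constraint is strict on $Y$, since otherwise it would have been added during the scan.

Each point of $Y$ is therefore a local minimizer of $f$ on $V$, and hence a global one. So $Y$ is a subset of the affine space $Y'=\operatorname{argmin}_Vf$. It is nonempty, closed and relatively open in $Y'$, so $Y=Y'$.

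It follows that any solution $(y,\lambda)$ of

$$Qy+A_E\lambda=b,\qquad A_E^\top y=c_E$$

gives an optimal $y$. This system has at most $2m$ unknowns, and Lemma 2 solves it. For the last claim, take $f=0$. ∎

**Proposition 3.** If $A^\top y\le c$ is infeasible, it is lean to compute a solution of (1).

*Proof.* We use the deletion filter of Chinneck and Dravnieks [30]. Start with $C=\varnothing$. For $j=n,\dots,1$, add $j$ to $C$ if the subsystem indexed by $C\cup[j-1]$ is feasible.

After $j$ is processed, the subsystem $C\cup[j-1]$ is infeasible. Hence the final $C$ is infeasible. For each $j\in C$, the set $C\setminus\{j\}$ is contained in the feasible subsystem that was tested at step $j$. So $C$ is a minimal infeasible set, and Helly's theorem gives $|C|\le m+1$. Since $C$ only grows, this bound holds throughout, and the scan is lean.

By Farkas' lemma, the polyhedron

$$\{x_C\ge0:A_Cx_C=0,\ c_C^\top x_C=-1\}$$

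is nonempty. It has at most $m+1$ variables, so Proposition 2 finds a point in it. Set the other coordinates of $x$ to zero. ∎

### 4.3 Proof of Theorem 2

Item 1 follows from Propositions 1 and 3. For item 2, apply Propositions 1 and 2 to the system $A^\top y\le0$, $Qy=0$, $b^\top y\ge1$.

If neither (1) nor (2) has a solution, Proposition 2 gives an optimal $y$. Put $r=b-Qy$ and $I=\{j:a_j^\top y=c_j\}$. By optimality, the following system in $u\in\mathbf R^m$ is infeasible:

$$a_j^\top u\le0\quad(j\in I),\qquad-r^\top u\le-1.$$

This system is a lean function of the input, so neither $y$ nor $I$ has to be stored. After clearing denominators, Proposition 3 yields $x_I\ge0$ and $x_0>0$ with $A_Ix_I=x_0r$. Extend $x_I/x_0$ by zeros. Together with $y$, this vector solves (3).

The procedures are nested to a fixed depth, so the whole computation is lean by Lemma 1. ∎

## 5 A lower bound for floating-point methods

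Theorem 2 uses integer arithmetic on individual coordinates. This section shows that the operations of the usual first-order methods cannot replace it, even for a symmetric system $Ay=b$ with free variables.

**Definition 1.** A *vector method with $S$ registers and $\beta$ bits* keeps $S$ vectors in $\mathbf R^n$. Initially the first is $b$ and the others are zero. It may

- overwrite a register with any linear combination of registers;
- read the inner product of two registers;
- overwrite a register with $Av+\xi$, where $v$ is a register and $\xi$ is an arbitrary error with $\|\xi\|\le2^{-\beta}\|v\|$.

The first two operations are exact. Scalar computation and scalar memory are unrestricted, and the method's choices may be random.

With free variables, the proximal steps of PDHG are affine. The definition thus covers PDHG started at zero, with any scalar step sizes, restarts, averaging or limited-memory Anderson acceleration. It also covers conjugate gradients. It does not cover diagonal preconditioning.

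**Theorem 3.** Let $S,\beta,\ell$ be positive integers and let $n\ge(S+1)(\beta+1)(\ell+1)$. There are a symmetric $A\in\mathbf R^{n\times n}$ with $\|A\|\le1$ and unit vectors $b^0,b^1$ with the following properties.

1. The system $Ay=b^1$ has a solution of norm at most $4\cdot128^\ell$.
2. Every $y$ satisfies $\|Ay-b^0\|\ge4/5$.
3. For every vector method with $S$ registers and $\beta$ bits, the errors can be chosen so that it reads the same inner products on both instances, as long as it uses at most $2^\ell/10$ products with $A$.

**Remark 5.** Suppose a method always tells these cases apart with a number of products polynomial in $n$ and $\ell$. Taking $\ell=C\log n$, for a large constant $C$, forces $S\beta=\Omega(n/\log n)$. Its vectors then occupy $\Omega(n^2/\log n)$ bits. The obstruction is not that rounding hides the answer: we may take $\beta\ge8(\ell+1)$, so that the error level is far below every positive eigenvalue of $A$.

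The proof uses a polynomial inequality of the kind studied in [23]. Let $C_\beta$ be the Chebyshev polynomial of degree $\beta$. Define

$$\Lambda_0=\{x:|C_\beta(x-2)|\le2^{-\beta}\}\subseteq[1,3],\qquad\omega_s=\frac{128^{-s}}4,\qquad\Lambda=\bigcup_{s=0}^\ell\omega_s\Lambda_0.$$

Substituting $x-2=\cos\vartheta$ shows that $\Lambda_0$ consists of $\beta$ disjoint intervals. Each contains a zero of $C_\beta(x-2)$ and lies within $\arcsin(2^{-\beta})/\beta\le2^{1-\beta}$ of it. So $\Lambda\subseteq[\omega_\ell,\frac34]$ consists of $\beta(\ell+1)$ disjoint intervals $I_c$. Each $I_c$ lies within $2^{-\beta}$ of a point $\lambda_c\in I_c$.

**Lemma 5.** Every polynomial $p$ of degree at most $2^\ell/5$ satisfies $|p(0)|\le2\max_\Lambda|p|$.

*Proof.* Let $J(\zeta)=\zeta+\sqrt{\zeta^2-1}$, with the branch chosen so that $|J|\ge1$. Then $|\zeta|\le|J(\zeta)|\le2|\zeta|+1$. Define

$$g(z)=\frac1\beta\log\big|J\big(2^\beta C_\beta(z-2)\big)\big|.$$

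This function is continuous and nonnegative on $\mathbf C$. It vanishes on $\Lambda_0$, is harmonic elsewhere, and equals $\log|z|+O(1)$ at infinity.

We have $2^\beta C_\beta(z-2)=\frac12\,4^\beta\prod_i(z-x_i)$, with all $x_i\in[1,3]$. Consequently,

$$g(z)\le\log25\quad(|z|\le3),\qquad g(z)\ge2\log25\quad(|z|=384).$$

Assume $|p|\le1$ on $\Lambda$, and let $M_s$ be the maximum of $\max\{0,\log|p|\}$ on the disc $|z|\le3\omega_s$.

The function $\log|p(\omega_0z)|-(\deg p)\,g(z)$ is subharmonic off $\Lambda_0$, bounded above at infinity, and nonpositive on $\Lambda_0$. The maximum principle gives $M_0\le(\deg p)\log25$.

For $s\ge1$, consider

$$\log|p(\omega_sz)|-\frac{M_{s-1}}{2\log25}\,g(z).$$

It is nonpositive on $\Lambda_0$. It is also nonpositive on $|z|=384$, because $384\omega_s=3\omega_{s-1}$. The maximum principle gives $M_s\le M_{s-1}/2$. Hence $\log|p(0)|\le M_\ell\le\frac15\log25<\log2$. ∎

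*Proof of Theorem 3.* **Two measures.** Let $D=\lfloor2^\ell/5\rfloor$. By Lemma 5 and the Hahn–Banach and Riesz theorems, there is a signed measure $\nu=\nu^+-\nu^-$ on $\Lambda$, of total variation at most $2$, such that $\int p\,d\nu=p(0)$ whenever $\deg p\le D$.

Taking $p=1$ shows that $a=\nu^+(\Lambda)$ lies in $[1,\frac32]$. Let $\mathbf 1_0$ be the unit mass at zero. Then

$$\mu_1=\frac{\nu^+}a,\qquad\mu_0=\frac{\mathbf 1_0+\nu^-}a$$

are probability measures with the same moments up to degree $D$. Moreover, $\mu_0(\{0\})\ge\frac23$.

**The instances.** Add the set $I_0=\{0\}$, with $\lambda_0=0$. Split $\mathbf R^n$ into blocks of dimension at least $S+1$, one for each $I_c$. Let $A$ act as $\lambda_cI$ on block $c$. For $\iota\in\{0,1\}$, choose $b^\iota$ with $\|b_c^\iota\|^2=\mu_\iota(I_c)$.

Item 1 holds because $b^1$ vanishes on the kernel block and all other eigenvalues are at least $\omega_\ell$. Item 2 holds because $\sqrt{2/3}>4/5$.

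**The errors.** Fix $\iota$. We attach to each register $v$ a polynomial $p_v$, of degree at most the number of products so far. We maintain, for all registers $u,v$ and all blocks $c$,

$$\langle u_c,v_c\rangle=\int_{I_c}p_up_v\,d\mu_\iota.\tag{10}$$

This holds initially, with $p_b=1$ and the other polynomials zero. Linear combinations preserve it.

Suppose the method asks for $Av$. By (10), in block $c$ the span of the registers is isometric to the span of their polynomials in $L^2(I_c,\mu_\iota)$. The block has dimension at least $S+1$, so this isometry extends to the polynomial $\lambda p_v(\lambda)$. Let $u_c$ be its image. Then

$$\|u_c-\lambda_cv_c\|^2=\int_{I_c}(\lambda-\lambda_c)^2p_v^2\,d\mu_\iota\le4^{-\beta}\|v_c\|^2.$$

Summing over the blocks shows that $u$ is an admissible answer. It satisfies (10) with $p_u(\lambda)=\lambda p_v(\lambda)$.

After $k\le2^\ell/10$ products, every inner product is the integral of a polynomial of degree at most $2k\le D$. It therefore has the same value under $\mu_0$ and $\mu_1$. By induction, for each outcome of its random choices, the method performs the same operations and reads the same numbers on both instances. ∎

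## 6 Conclusions and future directions

Linear and convex quadratic programs can be solved, or certified to have no solution, in polynomial time with a constant number of vectors of machine words. Methods restricted to linear combinations, inner products and rounded products cannot do this. Three questions remain.

The first concerns speed. Our algorithm recomputes every digit whenever it needs it, and we have not tried to limit the cost. It would be useful to know the smallest exponent compatible with $O(m)$ words.

The second concerns strong polynomiality. Our number of steps depends on $L$. In view of [10], one may ask for an algorithm with $O(m)$ real registers whose operation count depends only on $m$ and $n$.

The third concerns semidefinite programming. Our codes are short because a few constraints, named by their indices, describe the local geometry. The eigenvectors that play this role for the semidefinite cone have no such short names.
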